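# Nesterov acceleration in the Wasserstein space and under a lower curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Nesterov's acceleration holds in the Wasserstein space, with the Euclidean constants, for nonsmooth convex functionals such as the Kullback–Leibler divergence. An inertial forward–backward algorithm has error $\mathcal O(1/n^2)$ in the convex case and $\mathcal O((1-\sqrt{\mu/L})^n)$ in the strongly convex case. For a family of parameters that includes the critical one, its iterates converge narrowly to a minimizer. We also study a second order system whose gradient is evaluated at an extrapolated point. Written for the position and the extrapolated position, this system contains no velocity and makes sense in every space of nonnegative curvature. Under a compactness assumption it has global solutions with error $\mathcal O(1/t^2)$. A variant of the algorithm accelerates on every complete Riemannian manifold whose curvature is bounded from below.

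## 1 Introduction

Su, Boyd and Candès [SBC] related Nesterov's method [N] for a convex function $g$ to the equation
$$\ddot x(t)+\frac\alpha t\dot x(t)+\nabla g(x(t))=0,\tag{1}$$
along which $g(x(t))-\min g=\mathcal O(1/t^2)$ for $\alpha\ge3$. Alecsa, László and Pinţa [ALP] moved part of the inertia into the argument of the gradient and studied
$$\ddot x(t)+\frac\alpha t\dot x(t)+\nabla g\Big(x(t)+\Big(\gamma+\frac\beta t\Big)\dot x(t)\Big)=0.\tag{2}$$
They retained the rate, and they obtained Nesterov's algorithm itself by explicit discretization. A related system appears in [MJ]. The device is now called implicit Hessian damping; see [JL] for a recent use.

We are concerned with minimization over the space $\mathcal P_2(\mathbb R^m)$ of probability measures with finite second moment, endowed with the Wasserstein distance $W_2$. The model objective, going back to Jordan, Kinderlehrer and Otto [JKO], is
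$$\mathrm{KL}(\rho\|\pi)=\int V\,d\rho+\int\rho\log\rho,\qquad \pi=e^{-V}.$$
Assume $\mu I\preceq\nabla^2V\preceq LI$. Salim, Korba and Luise [SKL] proved that the forward–backward algorithm (see also [W]) has the rates $\mathcal O(1/n)$ and $(1-\mu/L)^n$ of the gradient method. It is natural to ask whether inertia improves them as it does in $\mathbb R^m$.

In continuous time, Taghvaei and Mehta [TM], Wang and Li [WL], and Chen, Li, Tse and Wright [CLTW] obtained accelerated rates for sufficiently regular solutions of Wasserstein analogues of (1). For the entropy these are compressible fluid equations, whose regularity cannot be taken for granted. Kinetic Langevin dynamics gives another form of acceleration in continuous time [CLW].

In discrete time, inertial particle methods were proposed in [LZC]. Accelerated rates are available when the objective is smooth and convex along all transport maps, since one can then work in a Hilbert space of maps [T]. This excludes the entropy. If $Z$ is a standard Gaussian vector, then $Z$ and $-Z$ have finite entropy and their midpoint does not.

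Another approach is Riemannian acceleration [AS, KY, MRCP]. These results use curvature bounds from both sides. For $m\ge2$ the Wasserstein space has nonnegative curvature but no upper curvature bound, and its geodesics cannot in general be extended.

Thus, to the best of our knowledge, it has remained open whether the Wasserstein forward–backward algorithm can be accelerated, even for $\mathrm{KL}(\cdot\|\pi)$. We show that it can.

### 1.1 A metric form of the system and the inertial algorithms obtained from it

Take $\beta=0$ and $\gamma>0$ in (2), and regard the argument $z=x+\gamma\dot x$ of the gradient as a second unknown. Then (2) becomes
$$\gamma\dot x=z-x,\qquad \dot z=c(t)(z-x)-\gamma\nabla g(z),\qquad c(t)=\frac1\gamma-\frac\alpha t,\quad t\ge t_0:=\alpha\gamma.\tag{3}$$
First order formulations of Hessian damping go back to [AABR]. In (3), $x$ moves toward $z$, while $z$ moves away from $x$ and descends along $g$. Unlike (1), this description involves no velocity that has to be transported.

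In a metric space $(\mathcal X,d)$ put
$$Q_M(x,z;p)=M\,d^2(z,p)-(M-1)\,d^2(x,p)+M(M-1)\,d^2(x,z).\tag{4}$$
In a Hilbert space this equals $\|x+M(z-x)-p\|^2$.

**Definition 1.** For $\lambda\ge0$, a point $y$ is a *$\lambda$-extrapolation* of $(x,z)$ if
$$d^2(y,p)\le Q_{1+\lambda}(x,z;p)\quad\text{for all }p\in\mathcal X.\tag{5}$$
A map $T_s:\mathcal X\to\operatorname{dom}g$ is a *descent step* of size $s>0$ and modulus $\mu\in[0,1/s]$ if
$$d^2(T_sy,p)+2s\big(g(T_sy)-g(p)\big)\le(1-s\mu)\,d^2(y,p)\quad\text{for all }y\in\mathcal X,\ p\in\operatorname{dom}g.\tag{6}$$

Except in Section 3.4, our results on (3) and its discretizations use the following assumptions, which we verify in Section 2.

* $\mathcal X$ is a complete geodesic space in which all extrapolations exist.
* $g:\mathcal X\to\mathbb R\cup\{+\infty\}$ is proper and lower semicontinuous, and attains its minimum $g^*$.
* Any two points of $\operatorname{dom}g$ are joined by a geodesic along which $g$ is convex. We write $[x,z]_\eta$ for the point at fraction $\eta$ of such a geodesic.
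* There are descent steps of all sizes $s\in(0,s_0]$.

Let $\eta\in(0,1]$, $h=\eta\gamma$ and $s=\eta\gamma^2\le s_0$. Starting from $x_0=z_0=u\in\operatorname{dom}g$, we discretize (3) with time step $h$:
$$\begin{cases}x_{n+1}=[x_n,z_n]_\eta,\\ y_n\text{ is a }\lambda_n\text{-extrapolation of }(x_n,z_n),\quad \lambda_n=h\,c(t_0+nh)=\eta\,\dfrac{n\eta}{n\eta+\alpha},\\ z_{n+1}=T_sy_n.\end{cases}\tag{7}$$
Letting $\eta\to0$ will produce solutions of (3). For $\eta=1$ we have $x_{n+1}=z_n$, and (7) becomes the algorithm
$$z_{-1}=z_0=u,\qquad y_n\text{ is a }\lambda_n\text{-extrapolation of }(z_{n-1},z_n),\qquad z_{n+1}=T_sy_n,\tag{8}$$
with $\lambda_n=n/(n+\alpha)$. In a Hilbert space, with the usual forward–backward step, this is a version of FISTA [BT].

**Remark 1.** Our main results are the following.

1. For $\alpha\ge3$, algorithm (8) has the Euclidean $\mathcal O(1/n^2)$ bound. For $\alpha>3$ its error is $o(1/n^2)$ (Theorem 10).
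2. With constant inertia, its error decays like $(1-\sqrt{s\mu})^n$ (Theorem 11).
3. For $\alpha\ge3$, the iterates in $\mathcal P_2(\mathbb R^m)$ converge narrowly to a minimizer (Theorem 14).
4. Under a compactness assumption, (3) has global solutions with error $\mathcal O(1/t^2)$ (Theorems 7 and 10).
5. On Riemannian manifolds, a lower curvature bound alone suffices for acceleration (Theorem 15).

### 1.2 An example

Let $g=\mathrm{KL}(\cdot\|\pi)$ with $0\le\mu\le L$, let $s=1/L$, and put
$$T_s\rho=\operatorname*{argmin}_\nu\Big\{\int\nu\log\nu+\frac1{2s}W_2^2\big(\nu,(\mathrm{id}-s\nabla V)_\#\rho\big)\Big\}.$$
Take any $\rho\in\mathcal P_2(\mathbb R^m)$ and set $z_{-1}=z_0=T_s\rho$. If $R_n$ is the optimal transport map from $z_n$ to $z_{n-1}$, then (8) reads
$$z_{n+1}=T_s\Big(\big((1+\lambda_n)\mathrm{id}-\lambda_nR_n\big)_\#z_n\Big).$$
Theorems 10 and 11, together with (6), give
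$$\mathrm{KL}(z_n\|\pi)\le\frac{2L\,W_2^2(\rho,\pi)}{(n+2)^2},\qquad \mathrm{KL}(z_n\|\pi)\le\frac L2\Big(1-\sqrt{\frac\mu L}\Big)^nW_2^2(\rho,\pi).\tag{9}$$
The first bound is for $\lambda_n=n/(n+3)$. The second is for $\mu>0$ and $\lambda_n=(\sqrt L-\sqrt\mu)/(\sqrt L+\sqrt\mu)$. Neither depends on the dimension.

The gain over the algorithm without inertia is real. Let $V(w)=(\mu w_1^2+Lw_2^2)/2+\text{const}$ on $\mathbb R^2$, and let $\rho$ be $\pi$ translated by $(1,0)$. The proximal step of the entropy preserves the mean, so $T_s^n\rho$ has mean $((1-\mu/L)^n,0)$. Talagrand's inequality then gives $\mathrm{KL}(T_s^n\rho\|\pi)\ge\frac\mu2(1-\mu/L)^{2n}$.

### 1.3 The organization of the paper

Section 2 establishes the existence of extrapolations, of descent steps and of global solutions. Section 3 introduces an energy functional for (7) and derives the error estimates and the convergence of the iterates. It ends with the case of a negative lower curvature bound. Section 4 contains concluding remarks.

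## 2 Existence

### 2.1 On extrapolations

**Lemma 2.** *In any metric space, let $r=d(x,z)$ and $\eta\in(0,1]$. Let $x'$ satisfy $d(x,x')=\eta r$ and $d(x',z)=(1-\eta)r$.*

*(i) $Q_M(x,z;p)\ge0$ for all $M\ge1$ and all $p$.*

*(ii) If $y$ is a $\lambda$-extrapolation of $(x,z)$, then $d(y,x')\le(1+\lambda-\eta)r$. In particular, $d(y,z)\le\lambda r$.*

*(iii) If all extrapolations exist, then*
$$d^2(x',p)\ge Q_\eta(x,z;p)\quad\text{for all }p.\tag{10}$$

**Proof.** (i) Since $d(x,p)\le d(z,p)+r$, we have $Q_M\ge\big(d(z,p)-(M-1)r\big)^2$.

(ii) Take $p=x'$ in (5). The right-hand side is
$$\big[(1+\lambda)(1-\eta)^2-\lambda\eta^2+\lambda(1+\lambda)\big]r^2=(1+\lambda-\eta)^2r^2.$$

(iii) Let $y$ be a $(1/\eta-1)$-extrapolation of $(x,x')$. Direct substitution gives $Q_{1/\eta}(x,x';z)=0$, so $y=z$. Hence $d^2(z,p)\le Q_{1/\eta}(x,x';p)$, which rearranges to (10). ∎

A geodesic space has nonnegative curvature in the sense of Alexandrov exactly when (10) holds along all its geodesics.

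**Proposition 3.** *(a) In $\mathcal P_2(\mathbb R^m)$, let $(X,Z)$ be any optimal coupling of $x$ and $z$. The law of $Z+\lambda(Z-X)$ is a $\lambda$-extrapolation of $(x,z)$.*

*(b) On a complete Riemannian manifold of nonnegative sectional curvature, $\exp_z(-\lambda\log_zx)$ is a $\lambda$-extrapolation of $(x,z)$. Here $\log_zx$ is the initial velocity of any minimizing geodesic $[0,1]\to\mathcal X$ from $z$ to $x$.*

*(c) A complete geodesic space has all extrapolations if and only if it has nonnegative curvature.*

**Proof.** In a Hilbert space,
$$\|w+\lambda v\|^2=(1+\lambda)\|w\|^2-\lambda\|v-w\|^2+\lambda(1+\lambda)\|v\|^2.\tag{11}$$

(a) Given $p$, the gluing lemma provides $P\sim p$ such that $(Z,P)$ is optimal too. Apply (11) in $L^2$ with $v=X-Z$ and $w=P-Z$. Then $\|v\|=W_2(x,z)$ and $\|w\|=W_2(z,p)$. Moreover $\|v-w\|\ge W_2(x,p)$ and $\|w+\lambda v\|\ge W_2(y,p)$, where $y$ is the law in question. This gives (5).

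(b) Put $v=\log_zx$ and $w=\log_zp$. Toponogov's hinge theorem [CE, Chapter 2], which requires only the side $w$ to be minimizing, states that
$$d(\exp_zv',p)\le\|v'-w\|\quad\text{for all }v'\in T_z\mathcal X.$$
Use it for $v'=v$ and $v'=-\lambda v$, and apply (11).

(c) Necessity is Lemma 2(iii). For sufficiency we use the gradient curve of the semiconcave function $\frac12d^2(\cdot,x)$ issuing from $z$ [AKP, Chapter 16]. It is a locally Lipschitz curve $\sigma:[0,\infty)\to\mathcal X$ such that, for every $p$ and almost every $t$,
$$\frac d{dt}d^2(\sigma,p)\le d^2(\sigma,p)+d^2(\sigma,x)-d^2(p,x).$$
The choice $p=x$ gives $d(\sigma(t),x)\le e^td(x,z)$. Inserting this bound and integrating, we find $d^2(\sigma(t),p)\le Q_{e^t}(x,z;p)$. Take $e^t=1+\lambda$. ∎

**Remark 4.** These are comparison arguments of a classical kind. Inequalities of the form (5) were used for second order time discretizations of Wasserstein gradient flows by Gallouët, Natale and Todeschi [GNT]; see also [MP]. What we add is that (5), although only an inequality, carries the whole theory of acceleration.

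### 2.2 On descent steps

On $\mathcal P_2(\mathbb R^m)$ consider $g=f+\psi$. We assume that $\psi$ is proper, lower semicontinuous and convex along generalized geodesics [AGS, §9.2], and that its domain is dense. Examples are the entropy, the internal energies satisfying McCann's condition, and potential and interaction energies with finite convex kernels [AGS, §9.3].

On $f$ we assume that for every $\rho$ there is $\xi_\rho\in L^2(\rho;\mathbb R^m)$ such that
$$\frac\mu2\|Z-Y\|^2\le f(\operatorname{law}Z)-f(\rho)-\mathbb E\langle\xi_\rho(Y),Z-Y\rangle\le\frac L2\|Z-Y\|^2\tag{12}$$
for all square integrable $Y,Z$ with $Y\sim\rho$. Then $f$ is continuous and convex along geodesics. For $f(\rho)=\int V\,d\rho$ one takes $\xi_\rho=\nabla V$.

The following is the inequality of [SKL]. We include a proof because extrapolated measures need not have densities.

**Proposition 5.** *(a) For $0<s\le1/L$, the map*
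$$T_s\rho=\operatorname*{argmin}_\nu\Big\{\psi(\nu)+\frac1{2s}W_2^2\big(\nu,(\mathrm{id}-s\xi_\rho)_\#\rho\big)\Big\}\tag{13}$$
*is a descent step for $f+\psi$ with modulus $\mu$.*

*(b) On a complete manifold of nonnegative sectional curvature, suppose $0\le\mu\le\operatorname{Hess}g\le L$. Then $T_sy=\exp_y(-s\nabla g(y))$ is a descent step with modulus $\mu$ for $0<s\le1/L$.*

**Proof.** (a) Put $\tilde\rho=(\mathrm{id}-s\xi_\rho)_\#\rho$. By [AGS, Theorem 4.1.2 and Lemma 9.2.7], the minimizer $\nu$ in (13) exists, is unique, and satisfies
$$W_2^2(\nu,p)+2s\big(\psi(\nu)-\psi(p)\big)\le W_2^2(\tilde\rho,p)-W_2^2(\tilde\rho,\nu).$$
Let $(Y,P)$ be an optimal coupling of $\rho$ and $p$, and set $\tilde Y=Y-s\xi_\rho(Y)$. By gluing, choose $Z\sim\nu$ with $(\tilde Y,Z)$ optimal. The right-hand side is then at most
$$\|\tilde Y-P\|^2-\|\tilde Y-Z\|^2=\|Y-P\|^2-\|Y-Z\|^2+2s\,\mathbb E\langle\xi_\rho(Y),P-Z\rangle.$$
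By (12), the expectation is at most $f(p)-f(\nu)-\frac\mu2\|Y-P\|^2+\frac L2\|Y-Z\|^2$. Since $sL\le1$, (6) follows.

(b) The hinge theorem and strong convexity give
$$d^2(T_sy,p)\le\|\log_yp+s\nabla g(y)\|^2\le(1-s\mu)d^2(y,p)+2s\big(g(p)-g(y)\big)+s^2\|\nabla g(y)\|^2.$$
The bound on the Hessian gives $s\|\nabla g(y)\|^2\le2\big(g(y)-g(T_sy)\big)$, and (6) follows. ∎

### 2.3 On global solutions

**Definition 2.** A *global solution* of (3) starting at $u$ is a pair of continuous curves $x,z:[t_0,\infty)\to\operatorname{dom}g$ with $x(t_0)=z(t_0)=u$ and $g\circ z$ locally bounded, such that for $t_0\le a\le b$,
$$\gamma\big[d^2(x,p)\big]_a^b\ge\int_a^b\big(d^2(z,p)-d^2(x,p)-d^2(x,z)\big)dt,\tag{14}$$
$$\big[d^2(z,p)\big]_a^b+2\gamma\int_a^b\big(g(z)-g(p)\big)dt\le\int_a^bc(t)\big(d^2(z,p)-d^2(x,p)+d^2(x,z)\big)dt.\tag{15}$$
Here $p$ ranges over $\mathcal X$ in (14) and over $\operatorname{dom}g$ in (15).

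**Remark 6.** For absolutely continuous curves in $\mathbb R^m$, these inequalities say that
$$\langle\gamma\dot x-(z-x),x-p\rangle\ge0,\qquad\langle\dot z-c(z-x),z-p\rangle+\gamma\big(g(z)-g(p)\big)\le0$$
for all $p$. This is (3), with the subdifferential in place of the gradient. For $g=\mathrm{KL}(\cdot\|\pi)$ they correspond, formally, to
$$\gamma\,\partial_tx+\operatorname{div}\big(x(R_{x\to z}-\mathrm{id})\big)=0,\qquad \partial_tz+c\operatorname{div}\big(z(\mathrm{id}-R_{z\to x})\big)=\gamma\big(\Delta z+\operatorname{div}(z\nabla V)\big),$$
where $R$ denotes optimal maps. The perturbation of the argument has turned the pressure term of a fluid equation into a diffusion.

We shall use the following condition.

**(C)** Bounded subsets of the sublevel sets of $g$ are relatively compact.

It holds on complete manifolds. It also holds for $\mathrm{KL}(\cdot\|\pi)$ when $V$ is convex and grows faster than quadratically; in that case take $f=0$ and $\psi=g$.

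**Theorem 7.** *Assume (C), and let $\alpha,\gamma>0$ and $u\in\operatorname{dom}g$. Along a sequence $h\to0$, the piecewise constant interpolants of (7) converge locally uniformly to a global solution of (3).*

**Proof.** Put $r_n=d(x_n,z_n)$, $\delta_n=d(z_n,z_{n+1})$ and $S_N=\sum_{n<N}\delta_n^2/h$. By (6) with $p=z_n$, Lemma 2(ii) and $\lambda_n\le\eta$,
$$\delta_n^2+2h\gamma\big(g(z_{n+1})-g(z_n)\big)\le\eta^2r_n^2.$$
Summation gives
$$S_N+2\gamma\big(g(z_N)-g^*\big)\le2\gamma\big(g(u)-g^*\big)+\gamma^{-2}\sum_{n<N}hr_n^2.$$
Since $r_0=0$ and $r_{n+1}\le(1-\eta)r_n+\delta_n$, the Cauchy–Schwarz inequality yields $r_n^2\le nhS_n$. The discrete Gronwall lemma now bounds $S_n$, $r_n$ and $g(z_n)$ on every bounded time interval, uniformly in $h$. Convexity bounds $g(x_n)$ as well. On such an interval,
$$d(x_n,x_j)\le Ch|n-j|,\qquad d(z_n,z_j)\le C\sqrt{h|n-j|}.$$
By (C), the interpolants take their values in a fixed compact set. The Arzelà–Ascoli theorem, in the form [AGS, Proposition 3.3.1], and a diagonal argument give continuous locally uniform limits $x,z$. Lower semicontinuity shows that $g$ is locally bounded along both.

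From (10) we obtain
$$\gamma\big(d^2(x_{n+1},p)-d^2(x_n,p)\big)\ge h\big(d^2(z_n,p)-d^2(x_n,p)-(1-\eta)r_n^2\big).$$
From (5) and (6) we obtain
$$d^2(z_{n+1},p)-d^2(z_n,p)+2h\gamma\big(g(z_{n+1})-g(p)\big)\le h\,c(t_0+nh)\big(d^2(z_n,p)-d^2(x_n,p)+(1+\lambda_n)r_n^2\big).$$
Sum these over the steps in $[a,b]$ and let $h\to0$. The distance terms converge uniformly. The term containing $g$ is handled by lower semicontinuity and Fatou's lemma. This proves (14) and (15). ∎

## 3 Convergence analysis

### 3.1 On an energy functional associated to the scheme (7)

The Euclidean proof follows an auxiliary point $x+M(z-x)$ with $M$ large, and relies on linear identities for that point. We never construct it, and use only the number $Q_M$. The next lemma works because each of the comparison inequalities (5) and (10) occurs with the favourable sign.

**Lemma 8.** *Let $x,z,p\in\operatorname{dom}g$ and $x'=[x,z]_\eta$. Let $y$ be a $\lambda$-extrapolation of $(x,z)$, and let $z'=T_sy$. For $M'\ge1$ and $M=\eta+M'(1+\lambda-\eta)$,*
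$$Q_{M'}(x',z';p)+2sM'\big(M'g(z')-(M'-1)g(x')-g(p)\big)\le Q_M(x,z;p).\tag{16}$$

**Proof.** Put $r=d(x,z)$ and $K=1+\lambda$. Inequality (6), combined with (5) and with Lemma 2(ii) respectively, gives
$$d^2(z',p)+2s\big(g(z')-g(p)\big)\le Q_K(x,z;p),$$
$$d^2(z',x')+2s\big(g(z')-g(x')\big)\le(K-\eta)^2r^2.$$
By (10) we also have $-d^2(x',p)\le-Q_\eta(x,z;p)$. Add these three inequalities with the nonnegative weights $M'$, $M'(M'-1)$ and $M'-1$. The left-hand side is that of (16).

For the right-hand side, write
$$Q_J(x,z;p)=d^2(x,p)+Jb+J^2r^2,\qquad b=d^2(z,p)-d^2(x,p)-r^2.$$
The coefficient of $d^2(x,p)$ is $1$, and that of $b$ is $M'K-(M'-1)\eta=M$. The coefficient of $r^2$ is
$$M'K^2-(M'-1)\eta^2+M'(M'-1)(K-\eta)^2=M^2.$$
So the right-hand side equals $Q_M(x,z;p)$. ∎

Let $\alpha\ge3$ and $p\in\operatorname{argmin}g$. We associate to (7) the energy
$$\mathcal E_n(p)=2h^2\theta_n^2\big(g(x_{n+1})-g^*\big)+Q_{\eta\theta_n}(x_n,z_n;p),\qquad\theta_n=\frac{n-1+\alpha/\eta}{\alpha-1}.\tag{17}$$
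Since $\eta\theta_n\ge1$, both terms are nonnegative.

**Proposition 9.** *For every $\eta\in(0,1]$ and $n\ge0$,*
$$\mathcal E_{n+1}(p)+2h^2\frac{\alpha-3}{\alpha-1}\,\theta_{n+1}\big(g(x_{n+1})-g^*\big)\le\mathcal E_n(p).\tag{18}$$

**Proof.** Substitution shows that $\eta\theta_n=\eta+\eta\theta_{n+1}(1+\lambda_n-\eta)$. Hence Lemma 8 applies with $M'=\eta\theta_{n+1}$ and $M=\eta\theta_n$, and $sM'=h^2\theta_{n+1}$.

Put $v_n=g(x_n)-g^*$. Convexity gives $\eta\big(g(z_{n+1})-g^*\big)\ge v_{n+2}-(1-\eta)v_{n+1}$. Therefore
$$M'g(z_{n+1})-(M'-1)g(x_{n+1})-g^*\ge\theta_{n+1}v_{n+2}-(\theta_{n+1}-1)v_{n+1},$$
and (16) yields
$$\mathcal E_{n+1}\le\mathcal E_n-2h^2\big(\theta_n^2-\theta_{n+1}^2+\theta_{n+1}\big)v_{n+1}.$$
Since $\theta_{n+1}-\theta_n=1/(\alpha-1)$, the bracket equals $\frac{\alpha-3}{\alpha-1}\theta_{n+1}+(\alpha-1)^{-2}$. ∎

### 3.2 Error estimates for the values

For algorithm (8) we write, from now on,
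$$G_n=g(z_n)-g^*,\qquad r_n=d(z_{n-1},z_n),\qquad e_n=d^2(z_n,p).$$
Inequality (6) at the point $z_n$, with Lemma 2(ii), gives
$$r_{n+1}^2+2sG_{n+1}\le(1-s\mu)\lambda_n^2r_n^2+2sG_n.\tag{19}$$

**Theorem 10.** *Let $\alpha\ge3$ and $p\in\operatorname{argmin}g$.*

*(i) Algorithm (8) with $\lambda_n=n/(n+\alpha)$ satisfies*
$$g(z_n)-g^*\le\frac{(\alpha-1)^2\big(d^2(u,p)+2s(g(u)-g^*)\big)}{2s(n+\alpha-1)^2}.\tag{20}$$
*If $u=T_su'$, the last factor of the numerator is at most $d^2(u',p)$.*

*(ii) If $\alpha>3$, then $g(z_n)-g^*=o(1/n^2)$ and $d(z_{n-1},z_n)=o(1/n)$.*

*(iii) The solutions given by Theorem 7 satisfy*
$$g(x(t))-g^*\le\frac{\frac12(\alpha-1)^2d^2(u,p)+t_0^2\big(g(u)-g^*\big)}{t^2},\qquad t\ge t_0.$$

**Proof.** Since $x_0=z_0=x_1=u$, Proposition 9 gives
$$2h^2\theta_n^2\big(g(x_{n+1})-g^*\big)\le d^2(u,p)+2h^2\theta_0^2\big(g(u)-g^*\big).$$
For $\eta=1$ this is (20), and the additional claim in (i) is (6). In general $h\theta_n=(t_0+(n-1)h)/(\alpha-1)$. Letting $h\to0$ and using lower semicontinuity proves (iii).

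For (ii) we follow Attouch and Peypouquet [AP]. By (18), $\sum\theta_nG_n<\infty$. Put $w_n=r_n^2+2sG_n$. Multiply (19) by $\theta_{n+1}^2$ and use $\theta_{n+1}\lambda_n=\theta_n-1$. This gives
$$\theta_{n+1}^2w_{n+1}+(2\theta_n-1)r_n^2\le\theta_n^2w_n+2s(\theta_{n+1}^2-\theta_n^2)G_n.$$
The last term is summable. Hence $\theta_n^2w_n$ converges and $\sum\theta_nw_n<\infty$. Since $\sum1/\theta_n=\infty$, the limit is zero. ∎

**Theorem 11.** *Suppose that $T_s$ has modulus $\mu>0$, and put $q=\sqrt{s\mu}$. Algorithm (8) with $\lambda_n\equiv\lambda=(1-q)/(1+q)$ satisfies*
$$g(z_n)-g^*\le(1-q)^n\Big(g(u)-g^*+\frac\mu2d^2(u,p)\Big).$$

**Proof.** Let $M=1/q$. By (5) and (6),
$$e_{n+1}+2sG_{n+1}\le(1-q^2)\big((1+\lambda)e_n-\lambda e_{n-1}+\lambda(1+\lambda)r_n^2\big).$$
Multiply this by $M$, add $M(M-1)$ times (19), and subtract $(M-1)e_n$. We have $(1-q^2)(1+\lambda)=2(1-q)$, $(1-q^2)\lambda=(1-q)^2$ and $sM^2=1/\mu$. Therefore
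$$Q_M(z_n,z_{n+1};p)+\frac2\mu G_{n+1}\le(1-q)\Big(Me_n-(M-1)e_{n-1}+\frac{1+q^2}{1+q}M(M-1)r_n^2+\frac2\mu G_n\Big).$$
As $q^2\le q$, the quantity $Q_M(z_{n-1},z_n;p)+\frac2\mu G_n$ contracts by the factor $1-q$ at each step. Its initial value is $d^2(u,p)+\frac2\mu G_0$. Lemma 2(i) concludes the proof. ∎

**Remark 12.** The coupling in Proposition 3(a) need not be exactly optimal. If its squared cost exceeds the optimum by $\varepsilon_n$, then (5) holds with an additive error $2\varepsilon_n$. For $\eta=1$, (18) then holds with an additive error $2\theta_{n+1}^2\varepsilon_n$. So the rate $\mathcal O(1/n^2)$ persists whenever $\sum n^2\varepsilon_n<\infty$.

### 3.3 The convergence of the generated iterates

In Euclidean and Hilbert spaces, convergence for $\alpha=3$ was proved recently by Jang and Ryu [JR] and by Boţ, Fadili and Nguyen [BFN]. They subtract the energies attached to two minimizers, and this argument applies to (17). In place of Opial's lemma we use two results of Naldi and Savaré [NS].

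**Lemma 13** ([NS]). *Let $(\rho_j)$ be bounded in $\mathcal P_2(\mathbb R^m)$ and converge narrowly to $\rho$. Then $g(\rho)\le\liminf g(\rho_j)$ for every lower semicontinuous geodesically convex $g$. Moreover, for every $\nu\in\mathcal P_2(\mathbb R^m)$,*
$$W_2^2(\nu,\rho)+\liminf W_2^2(\rho_j,\rho)\le\liminf W_2^2(\rho_j,\nu).$$

**Theorem 14.** *Let $\alpha\ge3$, and let $(z_n)$ be generated by (8) with $\lambda_n=n/(n+\alpha)$. If $\mathcal X=\mathcal P_2(\mathbb R^m)$, then $(z_n)$ converges narrowly to a minimizer of $g$. In any $\mathcal X$, if (C) holds, it converges to a minimizer in the metric $d$.*

**Proof.** By (17) and (18),
$$\theta_ne_n-(\theta_n-1)e_{n-1}\le\mathcal E_0(p).$$
Induction gives $e_n\le\mathcal E_0(p)$, so the sequence is bounded.

Let $p,p'$ be minimizers and put $\Delta_n=d^2(z_n,p)-d^2(z_n,p')$. Both energies converge, so
$$\mathcal E_n(p)-\mathcal E_n(p')=\theta_n\Delta_n-(\theta_n-1)\Delta_{n-1}$$
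has a limit $\ell$. Thus
$$\Delta_n-\ell=\Big(1-\frac1{\theta_n}\Big)(\Delta_{n-1}-\ell)+\frac{o(1)}{\theta_n}.$$
Since $\sum1/\theta_n=\infty$, we conclude that $\Delta_n\to\ell$.

In $\mathcal P_2(\mathbb R^m)$ the sequence is tight. By (20) and Lemma 13, all its narrow cluster points are minimizers. Let $p,p'$ be two of them. Along a subsequence converging to $p$, Lemma 13 gives $\ell\le-W_2^2(p,p')$. Along one converging to $p'$, it gives $\ell\ge W_2^2(p,p')$. Hence $p=p'$.

Under (C) the same reasoning applies to the cluster points for $d$, with equality in the last two inequalities. ∎

### 3.4 The case of a negative lower curvature bound

Negative curvature obstructs acceleration on large balls [CB], so some loss must now appear. Let $\mathcal X$ be a complete Riemannian manifold with sectional curvature at least $-1$. Other lower bounds reduce to this one by scaling.

The hinge theorem and the estimate of Zhang and Sra [ZS, Lemma 5] give
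$$d^2(\exp_yv,p)\le d^2(y,p)-2\langle v,\log_yp\rangle+\chi\big(d(y,p)\big)\|v\|^2,\qquad\chi(a)=a\coth a.\tag{21}$$
The function $\chi$ is increasing, $\chi(a)\le1+a$, and $\chi(1)<4/3$.

We compensate for the loss by stronger damping, as was done in continuous time in [AOBL]. We also omit the extrapolation after a long step.

**Theorem 15.** *Let $p$ be a minimizer of $g\in C^2(\mathcal X)$. Let $L,D>0$, $\zeta=D+2$ and $k=18\zeta$. Assume that $0\le\operatorname{Hess}g\le L$ on the closed ball $B(p,2D+2)$, and that*
$$D^2\ge d^2(u,p)+\frac kL\big(g(u)-g^*\big).\tag{22}$$
*Put $z_{-1}=z_0=u$, $\lambda_n=n/(n+k+1)$, and*
$$y_n=\begin{cases}\exp_{z_n}(-\lambda_n\log_{z_n}z_{n-1}),&d(z_{n-1},z_n)\le1,\\ z_n,&\text{otherwise},\end{cases}\qquad z_{n+1}=\exp_{y_n}\Big(-\frac1{2L}\nabla g(y_n)\Big).$$
*Then $d(z_n,p)\le D$ for all $n$, and*
$$g(z_n)-g^*\le\frac{2k^2\big(g(u)-g^*\big)+3kL\,d^2(u,p)}{(n+k)^2}.\tag{23}$$
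*Suppose also that $g-g^*\ge\frac\mu2d^2(\cdot,p)$ on the ball, with $\mu>0$. Then restarting every $\lceil2k+\sqrt{12kL/\mu}\,\rceil$ iterations reduces the error by a factor $\varepsilon\in(0,1/2)$ within $\mathcal O\big((\zeta+\sqrt{\zeta L/\mu})\log(1/\varepsilon)\big)$ gradient evaluations.*

**Proof.** Use $G_n,r_n,e_n$ as above. Put $\Gamma_n=\|\nabla g(y_n)\|/(2L)$ and $A=e_0+kG_0/(2L)$, so that $A\le D^2$. With $N=n+k$, define
$$\mathcal F_n=\frac{N^2}3r_n^2+\frac1L\Big(\frac{N^2}3+N\Big)G_n+N(e_n-e_{n-1})+ke_{n-1}.$$
Since $k\ge6$, we have $\mathcal F_0\le kA$. We prove by induction that $e_n\le A$ and that $\mathcal F_n$ is nonincreasing.

Assume both claims up to index $n$. Then $d(y_n,p)\le D+1$ and $\Gamma_n\le(D+1)/2$, so all geodesics used below stay in the ball. The bound on the Hessian gives $\big(g(z_{n+1})-g(y_n)\big)/L\le-\frac32\Gamma_n^2$. Together with (21) and convexity, this yields, for $a\in\{z_n,p\}$,
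$$d^2(z_{n+1},a)+\frac1L\big(g(z_{n+1})-g(a)\big)\le d^2(y_n,a)+\Big(\chi\big(d(y_n,a)\big)-\frac32\Big)\Gamma_n^2.$$
As $d(y_n,z_n)\le\min(1,\lambda_nr_n)$, the choice $a=z_n$ gives
$$r_{n+1}^2+\frac1LG_{n+1}\le\lambda_n^2r_n^2+\frac1LG_n-\frac16\Gamma_n^2.\tag{24}$$

We next claim that
$$d^2(y_n,p)\le e_n+\lambda_n(e_n-e_{n-1})+2\zeta r_n^2.$$
If $r_n\le1$, apply (21) at $z_n$ to $v=\log_{z_n}z_{n-1}$ and to $-\lambda_nv$, and add $\lambda_n$ times the first inequality to the second. If $r_n>1$, then $y_n=z_n$ and $e_{n-1}-e_n\le2Dr_n\le2\zeta r_n^2$. This proves the claim. The choice $a=p$ now gives
$$e_{n+1}-e_n+\frac1LG_{n+1}\le\lambda_n(e_n-e_{n-1})+2\zeta r_n^2+\zeta\Gamma_n^2.\tag{25}$$

Multiply (24) by $(N+1)^2/3$ and (25) by $N+1$, and add them. Then add $ke_n$ to both sides. The left-hand side is $\mathcal F_{n+1}$. The right-hand side is at most $\mathcal F_n$, because $(N+1)\lambda_n=n$ and
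$$\zeta(N+1)\le\frac{(N+1)^2}{18},\qquad\frac{(N+1)^2}3\le\frac{N^2}3+N,\qquad\frac{n^2}3+2\zeta(N+1)\le\frac{N^2}3.$$
It follows that $(N+1)e_{n+1}-(n+1)e_n\le\mathcal F_{n+1}\le kA$. Hence $e_{n+1}\le A$, which completes the induction.

The triangle inequality gives $e_n-e_{n-1}\ge-2r_n\sqrt{e_{n-1}}$. Therefore
$$\frac{N^2}3r_n^2+N(e_n-e_{n-1})+ke_{n-1}\ge(k-3)e_{n-1}\ge0.$$
Thus $N^2G_n\le3L\mathcal F_0=(k^2+3k)G_0+3kLe_0$, which implies (23).

Under the growth condition, (23) gives $G_n\le G_0/2$ for the stated number $n$ of iterations. Then $e_n+kG_n/L\le A+kG_0/(2L)\le D^2$. So (22) holds again at the restart point, and the argument can be repeated. ∎

**Remark 16.** Condition (22) holds for every $D\ge d(u,p)+18(g(u)-g^*)/L+2$. The theorem needs no upper curvature bound, no injectivity radius and no assumption that the iterates stay bounded.

For comparison, the single loop method of Kim and Yang [KY] assumes two-sided curvature bounds and bounded iterates, and its leading term is at least of order $\zeta\sqrt{L/\mu}$. On Hadamard manifolds, [MRCP] reaches the order $\zeta+\sqrt{\zeta L/\mu}$ up to logarithmic factors, by nested loops. There $\zeta$ depends on $d(u,p)$ only, so the two results are directly comparable when $g(u)-g^*=\mathcal O\big(L(1+d(u,p))\big)$.

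## 4 Conclusions

Nesterov's algorithm expresses inertia through two positions. The energy method then needs only distances and a lower curvature bound. This gives Nesterov's rates for the Wasserstein forward–backward algorithm and the convergence of its iterates. For system (3), whose gradient is evaluated at an extrapolated point, it also gives a global accelerated flow.

Our Wasserstein bounds count iterations. Each iteration requires one optimal coupling and one proximal step, so we claim no improved running time for sampling. We also do not claim uniqueness for (14)–(15), and Theorem 10(iii) concerns the solutions obtained from (7). Two questions remain: whether (C) can be removed from Theorem 7, and whether the optimal coupling of consecutive iterates can be replaced by the coupling that the particles already carry.
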